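# Linear independence of twist knots and double twist knots in the rational concordance group

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove that the twist knots $K_n$, $n\ne 0,1,2$, are linearly independent in the topological rational knot concordance group. More generally, we determine all relations among double twist knots in this group. We also prove independence theorems for twisted doubles of arbitrary knots. The proof applies Fourier analysis to Casson–Gordon signatures of long pieces of an infinite cyclic cover.

## 1. Introduction

Manifolds are oriented and topological, and discs are locally flat, unless we say otherwise. A knot in $S^3$ is *rationally slice* if it bounds a disc in a rational homology 4-ball. Let $\mathcal C$ be the concordance group and $\mathcal C_{\mathbb Q}$ its quotient by the rationally slice knots.

Let $K(a,b;J,J')$ be the boundary, with either orientation, of the plumbing of two annuli with cores $J,J'$ and framings $a,b$. It has Seifert matrix $\begin{pmatrix}a&1\\0&b\end{pmatrix}$ and Alexander polynomial $ab(t-2+t^{-1})+1$. Writing $U$ for the unknot, we have these special cases:

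- the *double twist knots* $K(a,b)=K(a,b;U,U)$;
- the *twisted doubles* $D_n(J)=K(-1,n;U,J)$;
- the *twist knots* $K_n=D_n(U)$.

We have $K(a,b)=K(b,a)$ and $-K(a,b)=K(-a,-b)$. The knot $K(a,b)$ is trivial if $ab=0$, smoothly slice if $|a+b|=1$, and smoothly rationally slice if $a+b=0$; see [Cha07, Lee25].

### Previous results

In $\mathcal C_{\mathbb Q}$, the best results I know are due to Lee.

- In [Lee24, Theorems 1.1 and 1.3] he shows that the twist knots of order two in Cha's algebraic rational concordance group generate a subgroup of infinite rank in $\mathcal C_{\mathbb Q}$. His criterion requires strongly irreducible Alexander polynomials and a nonzero von Neumann $\rho$-invariant. He asks whether $K_{m^2}$ has infinite order, and whether it can be rationally slice for $m\le 8$.
- In [Lee25] he shows that $K_n$ is not rationally slice for $n\neq0,1,2$, except possibly for $n=2^2,3^2,\dots,8^2$. Using Donaldson's theorem, he also shows that each $K(a,b)$ with $ab\ne0$ and $|a+b|\ge2$ has infinite order in the *smooth* rational concordance group.

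In $\mathcal C$, Casson and Gordon [CG78, CG86] showed that $K_0$ and $K_2$ are the only slice twist knots. Independent subfamilies were found in [Jia81, LN01, Tam02, Dav10], and Iltgen [Ilt20] bounded the stable 4-genus of twist knots from below. Davis [Dav12] proved that the twist knots of algebraic order two are independent, with twelve possible exceptions. S.-G. Kim [Kim05] proved that for any $J$, all but finitely many of the algebraically slice $D_n(J)$ are independent. Independence of the $K_n$, $n\neq 0,1,2$, in the *smooth* concordance group follows from Lisca's work [Lis07], as noted in [Dav12].

### New results

**Theorem 1.** *The knots $K(a,b)$ with $a\ge b$, $ab\ne0$ and $a+b\ge2$ are linearly independent in $\mathcal C_{\mathbb Q}$. They therefore form a basis of the subgroup generated by all double twist knots. In particular, the twist knots $K_n$, $n\in\mathbb Z\setminus\{0,1,2\}$, are linearly independent in $\mathcal C_{\mathbb Q}$.*

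Since $K_0,K_1,K_2$ are rationally slice, this is the optimal form of [Lee24, Theorem 1.3]. It answers Lee's question, settles the seven cases left open in [Lee25], and strengthens the smooth theorem of [Lee25] to linear independence in the topological category. To my knowledge, even the statement about twist knots is new in $\mathcal C$.

Let $\sigma_J(\theta)$ be the Levine–Tristram signature of $J$ at $e^{2\pi i\theta}$, with the convention that the right-handed trefoil has signature $-2$. Put $\rho_0(J)=\int_0^1\sigma_J(\theta)\,d\theta$. Theorem 1 comes from the following obstruction.

**Theorem 2.** *Let $G_j=K(a_j,b_j;J_j,J_j')$ for $1\le j\le s$, with repetitions allowed. Assume that $|a_jb_j|\ge2$ for all $j$, and that*
$$\{a_i,b_i\}\ne\{-a_j,-b_j\}\quad\text{for all } i,j,\text{ including } i=j. \tag{1}$$
*If $G_1\#\cdots\#G_s$ is rationally slice, then for every $j$ the integer $1-4a_jb_j$ is a perfect square, and*
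$$\Big|(a_j+b_j)\Big(1+\frac1{a_jb_j}\Big)+3\rho_0(J_j)+3\rho_0(J_j')\Big|<1. \tag{2}$$

**Corollary 3.**

(a) *For any choice of knots $J_n$, the knots $D_n(J_n)$ with $|n|\ge2$ and $4n+1$ not a perfect square are linearly independent in $\mathcal C_{\mathbb Q}$.*

(b) *For any knot $J$, the knots $D_n(J)$ with $|n|\ge2$ are linearly independent in $\mathcal C_{\mathbb Q}$ once at most one value of $n$ is omitted.*

The omission in (b) is necessary, since $D_2(U)$ is slice.

**Corollary 4.** *In both the smooth and the topological concordance group, the double twist knots generate $\mathbb Z^\infty\oplus(\mathbb Z/2)^\infty$. The knots of Theorem 1 are a basis of the first summand, and the $K(a,-a)$, $a\ge1$, are a basis of the second.*

### Method

We cut a piece of length $r$ out of the infinite cyclic cover associated with a rational slice disc. The Casson–Gordon signatures of its boundary are bounded independently of $r$. Up to bounded error and an additive constant, they are also Birkhoff sums $\sum_{i=0}^{r-1}F(\chi\circ T^i)$ of an explicit function $F$. Hence the Fourier coefficients of $F$ sum to zero along orbits of $T$. The asymptotics of these orbit sums detect the individual twisting numbers $a_j$ and $b_j$.

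Bounding signatures in growing covers is an idea of Casson and Gordon [CG78], and averaging over characters goes back to Cooper [Coo82]. Summing Fourier coefficients along orbits is classical in ergodic theory; compare [Kac46].

## 2. Signature estimates

For a prime $p$, a *$p$-character* on a space $Y$ is a homomorphism $\chi:H_1(Y;\mathbb Z)\to\frac1p\mathbb Z/\mathbb Z\subset\mathbb R/\mathbb Z$. If $Y$ is a closed 3-manifold, some positive multiple $k(Y,\chi)$ bounds a compact 4-manifold $(X,\chi)$. The Casson–Gordon invariant [CG78] is
$$\sigma(Y,\chi)=\tfrac1k\big(\operatorname{sign}_\chi X-\operatorname{sign}X\big),$$
where $\operatorname{sign}_\chi$ is the signature twisted by $e^{2\pi i\chi}$. Topological manifolds $X$ may be used, because the reduced topological bordism group $\widetilde\Omega_4(B\mathbb Z/p)$ is finite. The invariant is additive under disjoint union and vanishes for trivial $\chi$.

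The next two lemmas are standard; compare [Gil81].

**Lemma 2.1.** *If $\chi$ is a $p$-character on a compact 4-manifold $X$, then $|\sigma(\partial X,\chi)|\le2\dim H_2(X;\mathbb F_p)$.*

*Proof.* Replace $X$ by a homotopy equivalent finite complex. The twisted chain complex is defined over $\mathbb Z[\zeta]$, where $\zeta=e^{2\pi i/p}$. Modulo $1-\zeta$ it becomes the chain complex with $\mathbb F_p$ coefficients. Ranks of matrices cannot increase under reduction, so the twisted second Betti number is at most $\dim H_2(X;\mathbb F_p)$. So is the untwisted one. ∎

**Lemma 2.2.** *Let $\gamma$ be an essential simple closed curve on an embedded torus $\Theta\subset Y$, with $\chi(\gamma)=0$. Form $Y'$ by cutting $Y$ along $\Theta$ and Dehn filling both new boundary tori along $\gamma$. Then $|\sigma(Y,\chi)-\sigma(Y',\chi)|\le2$.*

*Proof.* Attach a 2-handle to $Y\times I$ along $\gamma$, framed by $\Theta$. Then attach a 3-handle along the sphere obtained by compressing $\Theta$. This gives a cobordism $X$ from $Y$ to $Y'$ over which $\chi$ extends. With twisted or untwisted complex coefficients, $\dim H_2(X,Y)\le1$. So both signatures of $X$ have absolute value at most 1. ∎

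Define functions on $\mathbb R/\mathbb Z$ by $B(0)=P(0)=0$ and
$$B(\theta)=\theta-\tfrac12,\qquad P(\theta)=2\theta(1-\theta)\qquad(0<\theta<1).$$
The function $B$ is odd.

We use the surgery formula of Cimasoni and Florens [CF08, Theorem 6.7]. Let $Y$ be integral surgery on a link $L\subset S^3$ with linking matrix $\Lambda$. Suppose that a $p$-character $\chi$ takes nonzero values $\theta_i\in(0,1)$ on all the meridians. The formula states that
$$\sigma(Y,\chi)=\sigma_L(\theta)-\sum_{i<j}\Lambda_{ij}-\operatorname{sign}\Lambda+2\sum_{i,j}(1-\theta_i)\theta_j\Lambda_{ij}.$$
Equivalently,
$$\sigma(Y,\chi)=\sigma_L(\theta)-\operatorname{sign}\Lambda+\sum_i\Lambda_{ii}P(\theta_i)-4\sum_{i<j}\Lambda_{ij}B(\theta_i)B(\theta_j). \tag{3}$$

Here $\sigma_L(\theta)$ is the multivariable signature at $(e^{2\pi i\theta_1},e^{2\pi i\theta_2},\dots)$. We need the following properties [CF08, §2]. It is the signature of a form on the first homology of a C-complex for $L$, so it is bounded in terms of the unframed link. It is the Levine–Tristram signature for a knot, vanishes for Hopf links, and is additive under connected sum.

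**Lemma 2.3.** *Let $Z$ be a compact 3-manifold whose boundary consists of tori. Give each torus a basis $(\mu_i,\ell_i)$, oriented like the meridian and longitude of a link exterior. For a vector of integers $e$, let $Z(e)$ be the filling along the slopes $\ell_i+e_i\mu_i$. There is a constant $C_Z$ such that*
$$\Big|\sigma(Z(e),\chi)-\sum_ie_iP(\chi(\mu_i))\Big|\le C_Z$$
*for all $e$, all primes $p$, and all $p$-characters $\chi$ on $Z(e)$ such that $e_i=0$ whenever $\chi(\mu_i)=0$.*

*Proof.* We may assume that $Z$ is connected. If $\chi$ is trivial, both terms vanish, so assume it is not.

Apply the Lickorish–Wallace theorem to the filling of $Z$ along the $\mu_i$. This presents $Z(e)$ as integral surgery on a fixed link $L'\cup L''\subset S^3$. The components of $L'$ have meridians $\mu_i$ and framings $e_i+k_i$, with $k_i$ fixed. The framings of $L''$ are fixed.

Choose a component $A$ with $\chi(\mu_A)\ne0$. Let $\mathcal S$ be the set of components whose meridians lie in $\ker\chi$. By hypothesis, their framings do not involve $e$. Slide $A$ once over each member of $\mathcal S$. The meridian class $\mu$ of such a member becomes $\mu-\mu_A$, and the other meridian classes are unchanged. So $\chi$ is now nonzero on every meridian.

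The new unframed link depends only on $(A,\mathcal S)$. The framing of $A$ has changed by an integer depending only on $(A,\mathcal S)$, and the other framings are unchanged. There are finitely many pairs $(A,\mathcal S)$. Hence everything on the right of (3), except $\sum e_iP(\chi(\mu_i))$, is uniformly bounded. ∎

## 3. The zero surgery as a plumbing

A graph with integer weights on its vertices and signs on its edges determines a 3-manifold, the boundary of the plumbing of disc bundles over spheres. For a tree, this manifold is surgery on a link with one framed unknot for each vertex and one Hopf clasp of the given sign for each edge. The meridians are the circle fibres.

Attaching a leaf of weight $a$ amounts to doing $a$-framed surgery on a fibre. We say that the leaf is *decorated by $J$* if $J$ is first tied locally into that fibre.

**Lemma 3.1.** *The zero surgery $M$ on $K=K(a,b;J,J')$ is the plumbed manifold of the following graph. Two vertices $u,v$ of weight $0$ are joined by two edges of opposite signs. A leaf $x$ of weight $a$, decorated by $J$, is attached to $u$. A leaf $y$ of weight $b$, decorated by $J'$, is attached to $v$.*

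*Proof.* Draw the 0-framed Borromean rings $R_0\cup R_1\cup R_2$ so that $R_0$ bounds a standard punctured torus, made of a disc and two untwisted bands, and $R_1,R_2$ encircle the bands. Add a meridian $A_1$ of $R_1$, with $J$ tied into it and framing $a$. Add a meridian $A_2$ of $R_2$, with $J'$ tied into it and framing $b$.

Slide both strands of the $i$th band over $A_i$ so as to free the band from $R_i$. Then $R_i$ is a 0-framed meridian of $A_i$, and the pair can be erased. The component $R_0$ has become $K$ with framing 0. So the five-component link presents $M$.

On the other hand, $R_1\cup R_2$ is the Bing double of a meridian of $R_0$. It is a closed chain of two circles, with clasps of opposite signs, running once around $R_0$. Reading $R_0$ as a dotted circle, we obtain the standard diagram of the stated plumbing [GS99, §6.1]. ∎

Let $\Theta\subset M$ be the plumbing torus of the negative edge. It is connected and nonseparating, so it is dual to a generator of $H^1(M)\cong\mathbb Z$. The infinite cyclic cover $\widetilde M$ is therefore plumbed along the tree with vertices $x(i),u(i),v(i),y(i)$, $i\in\mathbb Z$, and with

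- positive edges $x(i)u(i)$, $u(i)v(i)$ and $v(i)y(i)$;
- negative edges $v(i-1)u(i)$.

We call the edges between $u$-vertices and $v$-vertices *spine edges*. Reversing the direction of the tree interchanges $(a,J)$ and $(b,J')$. Theorem 2 is symmetric under this interchange, so we may assume that the deck transformation $T$ given by the meridian of $K$ is the shift $i\mapsto i+1$.

Let $\Theta_i$ be the lift of $\Theta$ at the edge $v(i-1)u(i)$, and let $M[r]$ be the part of $\widetilde M$ between $\Theta_0$ and $\Theta_r$. Let $L_r$ be the link of the subtree spanned by the vertices with $0\le i<r$ and the two *end* vertices $v(-1)$ and $u(r)$. Then $M[r]$ is obtained by removing neighbourhoods of the two end components of $L_r$ and doing surgery on all the others.

In particular, $H_1(\widetilde M)$ is generated by meridians. Write $x,u,v,y$ for the meridian classes at $i=0$. The rows of the linking matrix give
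$$u=-ax,\qquad y=(T-1)u,\qquad v=-by,\qquad x=(T^{-1}-1)v. \tag{4}$$
Suppose $ab\neq0$. Then each of $x,u,v,y$ generates $H_1(\widetilde M;\mathbb Q)$ over $\mathbb Q[T^{\pm1}]$. This vector space has dimension 2, the degree of the Alexander polynomial, and on it
$$T+T^{-1}=2-\frac1{ab}. \tag{5}$$
Both $H_0(\widetilde M;\mathbb Q)$ and $H_2(\widetilde M;\mathbb Q)$ have dimension 1.

## 4. Rational sliceness gives bounded Birkhoff sums

From now until the end of the proof of Theorem 2, assume its hypotheses, and assume that $G_1\#\cdots\#G_s$ is rationally slice. Let $M_j$ be the zero surgery on $G_j$.

**Lemma 4.1.** *For some $c\ge1$ there are a compact connected 4-manifold $W$, bounded by $c$ copies of $\bigsqcup_jM_j$, and a homomorphism $\phi:H_1(W)\to\mathbb Z$ with the following properties. It sends the knot meridian in each boundary component to $1$, and the associated infinite cyclic cover $\widetilde W$ has finite-dimensional rational homology.*

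*Proof.* The exterior of the slice disc is a rational homology circle whose first rational homology is generated by the meridian. Its boundary is the zero surgery on the connected sum. Glue on the standard cobordism to $\bigsqcup M_j$, which is built on $\bigsqcup M_j\times I$ from $s-1$ one-handles and $s-1$ two-handles identifying the meridians.

The result $W'$ has Euler characteristic 0 and $b_1(W')=1$. There is an epimorphism $H_1(W')\to\mathbb Z$ sending all the meridians to one integer $c\ge1$. Let $\widetilde W$ be the associated cover, with generating deck transformation $\tau$.

Since $b_1(W')=1$, the Wang sequence shows that $\tau-1$ is onto on $H_1(\widetilde W;\mathbb Q)$. This finitely generated $\mathbb Q[\tau^{\pm1}]$-module is therefore torsion. Thus $H_k(W';\mathbb Q(\tau))=0$ for $k=0,1$. The boundary is $\mathbb Q(\tau)$-acyclic, so duality gives the same for $k=3,4$. The Euler characteristic gives it for $k=2$. Hence $H_*(\widetilde W;\mathbb Q)$ is finite-dimensional. Take $W=\widetilde W/\langle\tau^c\rangle$. ∎

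Repeating each summand $c$ times changes neither the hypotheses nor the conclusion of Theorem 2. So we may assume that $\partial W=M_1\sqcup\dots\sqcup M_s$.

Let $T$ be the deck transformation of $\widetilde W\to W$ corresponding to $1\in\mathbb Z$. Put
$$H=H_1(\widetilde W;\mathbb Q),\qquad \Pi_j=\operatorname{im}\big(H_1(\widetilde M_j;\mathbb Q)\to H\big).$$
Let $x_j,u_j,v_j,y_j\in\Pi_j$ be the images of the classes in (4). Call $j$ *active* if $\Pi_j\ne0$. In that case all four vectors are nonzero.

**Lemma 4.2.** $\dim(\Pi_1+\dots+\Pi_s)=s$.

*Proof.* This is a form of Milnor duality [Mil68]. Use rational coefficients and put $h_k=\dim H_k(\widetilde W)$. All the homology modules are torsion over $\mathbb Q[T^{\pm1}]$. Poincaré–Lefschetz duality and universal coefficients over this ring give $\dim H_k(\widetilde W,\partial\widetilde W)=h_{3-k}$. In particular $h_3=0$.

Count dimensions in the exact sequence of the pair, on either side of the map $H_1(\partial\widetilde W)\to H$. Its kernel and its image both have dimension $h_1-h_2+s-h_0$. These dimensions add up to $2s$. ∎

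Regard $H$ as a discrete group, and give the compact group $\widehat H=\operatorname{Hom}(H,\mathbb R/\mathbb Z)$ its Haar probability measure. Restriction of characters to a subgroup of $H$ is surjective, so it preserves Haar measure.

For $w\in H$ write $B_w(\chi)=B(\chi(w))$. For active $j$, omitting the subscript $j$ on the right, define
$$\begin{aligned}F_j(\chi)={}&aP(\chi(x))+bP(\chi(y))+\sigma_J(\chi(x))+\sigma_{J'}(\chi(y))\\&-4\big(B_xB_u+B_yB_v+B_uB_v-B_uB_{T^{-1}v}\big)(\chi).\end{aligned} \tag{6}$$
Put $F_j=0$ for inactive $j$. Finally put
$$F=\sum_jF_j,\qquad S_{j,r}(\chi)=\sum_{i=0}^{r-1}F_j(\chi\circ T^i),\qquad S_r=\sum_jS_{j,r}.$$

**Proposition 4.3.** *There are a constant $C$ and real numbers $\kappa_r$ such that $|S_r-\kappa_r|\le C$ almost everywhere on $\widehat H$, for every $r\ge1$.*

*Proof.* Below, $O(1)$ denotes a quantity bounded independently of $r$, $p$ and $\chi$.

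*Step 1: cutting the cover.* By transversality [FQ90, §9.5], represent $\phi$ by a map $f:W\to\mathbb R/\mathbb Z$ such that $Z=f^{-1}(0)$ is a bicollared 3-manifold meeting each $M_j$ in its torus $\Theta$. Lift $f$ to $\tilde f:\widetilde W\to\mathbb R$. Put $Z_i=\tilde f^{-1}(i)$ and $W[r]=\tilde f^{-1}[0,r]$.

We may index the trees so that $Z_0$ meets each $\widetilde M_j$ in $\Theta_0$, since a fixed shift of an index changes $S_r$ by $O(1)$. Then
$$\partial W[r]=Z_0\cup\bigsqcup_jM_j[r]\cup Z_r.$$
By Mayer–Vietoris, $b_2(W[r])\le\dim H_2(\widetilde W;\mathbb Q)+2b_2(Z)$, which does not depend on $r$.

*Step 2: reduction to prime order.* Fix $r$, and let $\Gamma_r\subset H$ be the image of $H_1(W[r];\mathbb Z)$. It is a finitely generated free abelian group containing the meridian classes of the links $L_{j,r}$ of §3. So $S_r$ is pulled back from the torus $\operatorname{Hom}(\Gamma_r,\mathbb R/\mathbb Z)$.

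Let $D\subset\mathbb R/\mathbb Z$ be the finite set consisting of $0$ and the discontinuities of all $\sigma_{J_j}$ and $\sigma_{J'_j}$. Call a point $\chi$ of the torus *good* if $\chi(w)\notin D$ for every meridian class $w$ of every $L_{j,r}$ with $j$ active. These classes are nonzero. So the good points form an open set of full measure, on which $S_r$ is continuous.

Points of arbitrarily large prime order are dense in the torus. It therefore suffices to prove the estimate for good $\chi$ with $p\chi=0$, where the prime $p$ is so large that $\dim H_2(W[r];\mathbb F_p)=b_2(W[r])$. Such a $\chi$ is a $p$-character on $W[r]$, and Lemma 2.1 gives
$$\sigma(\partial W[r],\chi)=O(1).$$

*Step 3: cutting the boundary.* Each of the $2s$ tori of $\partial Z_0\cup\partial Z_r$ corresponds to an end component of some $L_{j,r}$. Let $\mu,\ell$ be the meridian and longitude of that component. If $j$ is active, then $\chi(\mu)\ne0$, and we choose an integer $e$ with $\chi(\ell+e\mu)=0$. If $j$ is inactive, then $\chi$ vanishes on $M_j[r]$, and we take $e=0$.

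Cut along all these tori and fill both sides along $\ell+e\mu$. Denote the filled pieces by a superscript $+$. Lemma 2.2 gives
$$\sum_j\sigma(M_j[r]^+,\chi)+\sigma(Z_0^+,\chi)+\sigma(Z_r^+,\chi)=O(1). \tag{7}$$
Let $E=\sum eP(\chi(\mu))$, summed over the $2s$ tori. This quantity need not be bounded, but it will cancel.

For inactive $j$, the term $\sigma(M_j[r]^+,\chi)$ is zero. For active $j$, the manifold $M_j[r]^+$ is integral surgery on $L_{j,r}$, and (3) applies. We compare (3) with (6).

- The link is an iterated connected sum of Hopf links and copies of $J_j$ and $J_j'$. So its multivariable signature is the sum of the knot signature terms in $S_{j,r}$.
- The framings give the $P$-terms of $S_{j,r}$ and two terms of $E$.
- The edges give the remaining terms of $S_{j,r}$, and one further term, of absolute value at most 1, from the edge $v(r-1)u(r)$.
- The signature of the linking matrix differs by at most 2 from that of the matrix $\Lambda_{j,r}$ obtained by deleting the two end components. The latter matrix does not depend on $\chi$.

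With $\kappa_r=\sum_{j\text{ active}}\operatorname{sign}\Lambda_{j,r}$, we obtain
$$\sum_j\sigma(M_j[r]^+,\chi)=S_r(\chi)-\kappa_r+E+O(1).$$

Seen from $Z_0$ or $Z_r$, each torus has the opposite orientation. So $(\mu,-\ell)$ is a basis as in Lemma 2.3, and the filling coefficient in this basis is $-e$. Up to deck translation, the manifolds $Z_0$ and $Z_r$ with these bases do not depend on $r$. Lemma 2.3 therefore gives
$$\sigma(Z_0^+,\chi)+\sigma(Z_r^+,\chi)=-E+O(1).$$
Substituting the last two equations into (7) finishes the proof. ∎

## 5. Fourier analysis

For a bounded measurable function $g$ on $\widehat H$ and $w\in H$, put
$$\hat g(w)=\int g(\chi)e^{-2\pi i\chi(w)}\,d\chi.$$
If $g(\chi)$ depends only on the restriction of $\chi$ to a subgroup, then $\hat g$ is supported on that subgroup. In particular, $\hat F$ is supported on a finitely generated subgroup $\Gamma\subset H$.

The Fourier series of $B$ is $-\sum_{k\ne0}e^{2\pi ik\theta}/(2\pi ik)$. So if $w,w'\in H$ are linearly independent, then
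$$\widehat{B_wB_{w'}}(kw+lw')=-\frac1{4\pi^2kl}\qquad(k,l\in\mathbb Z\setminus\{0\}), \tag{8}$$
and all other coefficients of $B_wB_{w'}$ vanish.

Write $F^{(i)}(\chi)=F(\chi\circ T^i)$. This function is obtained from $F$ by applying $T^i$ to every vector in (6). Its coefficient at $w$ is $\hat F(T^{-i}w)$.

**Lemma 5.1.** *Suppose that the vectors $T^iw$, $i\in\mathbb Z$, are distinct, and that $T^iw\notin\Gamma$ for $|i|>I$. Then $\Phi(w):=\sum_{i\in\mathbb Z}\widehat{F^{(i)}}(w)$ is zero.*

*Proof.* For $I\le k\le r-1-I$ we have
$$\widehat{S_r}(T^kw)=\sum_{i=0}^{r-1}\hat F(T^{k-i}w)=\Phi(w).$$
The vectors $T^kw$ are distinct and nonzero. Bessel's inequality for $S_r-\kappa_r$ and Proposition 4.3 give $(r-2I)|\Phi(w)|^2\le C^2$. Let $r\to\infty$. ∎

**Proposition 5.2.** *No $\Pi_j$ has dimension 2.*

*Proof.* Suppose that one of them, $\Pi$, has dimension 2. By (5), all indices $j$ with $\Pi_j=\Pi$ have the same product $N=a_jb_j$. The space $\Pi$ is a cyclic module, so the characteristic polynomial of $T$ on $\Pi$ is $t^2-(2-1/N)t+1$.

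Since $|N|\ge2$, we may choose a prime $q$ dividing $N$. Then $|2-1/N|_q>1$. By the Newton polygon, the roots $\lambda^{\pm1}$ lie in $\mathbb Q_q$, with $|\lambda|_q>1$. In particular, no $T^i$ with $i\neq0$ is scalar on $\Pi$.

*Step 1: nodes.* For every $j$ with $\Pi_j=\Pi$ and every $i\in\mathbb Z$, attach the pair $(a_j,T^ix_j)$ to the vertex $u(i)$ of the $j$th tree, and the pair $(b_j,T^iy_j)$ to the vertex $v(i)$. Call these pairs $(d,z)$ *nodes*, and count them with multiplicity. The meridian class at the vertex of a node $(d,z)$ is $-dz$.

Put $\Omega=N(T-1)$. From (4), again omitting $j$,
$$v=\Omega x,\qquad T^{-1}v=\Omega x+x,\qquad Tu=-\Omega y,\qquad u=-\Omega y-y.$$
Consider all the terms of all the functions $F^{(i)}$, $i\in\mathbb Z$. Since $B$ is odd, the terms belonging to the two spine edges at a node $(d,z)$ are, for both kinds of node,
$$4B_{dz}B_{\Omega z}-4B_{dz}B_{\Omega z+z}. \tag{9}$$

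The vector $z$ generates $\Pi$ as a module. This has two consequences. First, $z$ and $\Omega z$ form a basis of $\Pi$, so the two meridian classes of each of these edges form a basis. Second, $z$ is not an eigenvector of any $T^i$ with $i\ne0$, since that power would be scalar on $\Pi$. Hence each line through the origin contains the vectors $z$ of only finitely many nodes.

Since $|N|\ge2$, some node has $|d|\ge2$. Fix the line through its vector. Among the nodes on this line with $|d|\ge2$, choose one whose vector $z_0$ is shortest.

*Step 2: test frequencies.* For $m\in\mathbb Z$ put
$$w_m=\Omega z_0+mz_0.$$
No two of these vectors are parallel, and $T$ has at most two eigenlines in $\Pi$. So there is $m_0\ge2$ such that $w_m$ is not an eigenvector of $T$ for $m\ge m_0$. Fix $m\ge m_0$ and put $m_n=m+n!$.

The vectors $w_m$ and $Tw_m$ are independent over $\mathbb Q$, hence over $\mathbb Q_q$. So both coordinates of $w_m$ in an eigenbasis of $\Pi\otimes\mathbb Q_q$ are nonzero. Also $w_{m_n}\to w_m$ in the $q$-adic topology. In the maximum norm of the eigenbasis, there is therefore $\varepsilon>0$ with
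$$\|T^iw_{m_n}\|\ge\varepsilon|\lambda|_q^{|i|}\qquad\text{for all } i\in\mathbb Z\text{ and all large } n.$$

The group $\Gamma\cap\Pi$ is finitely generated, so it is bounded in this norm. Thus Lemma 5.1 applies to $w_{m_n}$ for all large $n$, with $I$ independent of $n$. It gives $\Phi(w_{m_n})=0$. Moreover, only a fixed finite set of terms contributes to these sums. We can therefore compute $\lim_n m_n\Phi(w_{m_n})$ term by term.

*Step 3: the limit.* There are three kinds of terms.

(i) Suppose a term does not belong to a spine edge of a tree with $\Pi_j=\Pi$. Then its coefficients are supported on a line, or on a plane other than $\Pi$. Such a subspace contains at most one of the $w_{m_n}$. The term contributes 0 to the limit.

(ii) Suppose a term is $\pm4B_wB_{w'}$, where $w,w'$ is a basis of $\Pi$ and neither vector is parallel to $z_0$. Then both coordinates of $z_0$ in this basis are nonzero, so both coordinates of $w_{m_n}$ grow linearly in $m_n$. By (8) the coefficient is $O(m_n^{-2})$. The term contributes 0 to the limit.

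(iii) The remaining terms are those in (9) for the nodes on the line $\mathbb Qz_0$. No term is counted twice, since the two meridian classes of a spine edge are independent. Write such a node as $(d,z)$ with $z_0=lz$ and $l\in\mathbb Q^\times$. For any integer $k$,
$$w_k=\frac{lk}{d}\,(dz)+l\,\Omega z=\frac{l(k-1)}{d}\,(dz)+l\,(\Omega z+z).$$
By (8), the coefficient of (9) at $w_k$ is zero unless $l\in\mathbb Z$. If $l\in\mathbb Z$ and $k\ge2$, it equals
$$-\frac{d}{\pi^2l^2}\left(\frac{[\,d\mid lk\,]}{k}-\frac{[\,d\mid l(k-1)\,]}{k-1}\right),$$
where a bracket is 1 if the condition holds and 0 otherwise.

Take $k=m_n$, and note that $m_n\equiv m \pmod d$ for large $n$. The equation $\lim_n m_n\Phi(w_{m_n})=0$ becomes
$$\sum_{\substack{\text{nodes }(d,\,z_0/l)\\ l\in\mathbb Z\setminus\{0\}}}\frac d{l^2}\Big([\,d\mid lm\,]-[\,d\mid l(m-1)\,]\Big)=0\qquad(m\ge m_0). \tag{10}$$

*Step 4: the contradiction.* Nodes with $|d|=1$ contribute zero to (10). For the other nodes in (10), the choice of $z_0$ forces $l=\pm1$.

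Let $\mathcal N$ be the finite nonempty collection of nodes $(d,\pm z_0)$ with $|d|\ge2$. For $m\in\mathbb Z$ put
$$h(m)=\sum_{\mathcal N}d\,[\,d\mid m\,].$$
Equation (10) says that $h(m)=h(m-1)$ for $m\ge m_0$. The function $h$ is periodic, so it is constant. Since $h(1)=0$, it is identically zero.

Let $\delta$ be the least value of $|d|$ on $\mathcal N$. Then $h(\delta)=0$ says that the numbers $d$ with $|d|=\delta$ sum to zero. So both $\delta$ and $-\delta$ occur. Hence there are indices $i,j$, possibly equal, with
$$\{a_i,b_i\}=\{\delta,N/\delta\},\qquad\{a_j,b_j\}=\{-\delta,-N/\delta\}.$$
This contradicts (1). ∎

## 6. Proofs of the main results

### Proof of Theorem 2

By Lemma 4.2 and Proposition 5.2, every $\Pi_j$ is a line and their sum is direct. Fix $j$, omit it from the notation where possible, and put $N=ab$.

The map $T$ acts on $\Pi_j$ by a rational root $\lambda$ of $t^2-(2-1/N)t+1$. The discriminant is $(1-4N)/N^2$, so $1-4N$ is a perfect square. It follows that $N<0$ and $\lambda>0$.

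Let $\overline F_j=\int F_j\,d\chi$. We claim that $\overline F_j=0$. Since the sum of the lines is direct, the restrictions of $\chi$ to them are independent random variables. Integrate the inequality of Proposition 4.3 over all these variables except the $j$th. This shows that $S_{j,r}$ is almost everywhere within $C$ of a constant. Its mean is $r\overline F_j$, so
$$|S_{j,r}-r\overline F_j|\le2C\quad\text{almost everywhere.} \tag{11}$$

For fixed $r$, the vectors occurring in $S_{j,r}$ are nonzero integer multiples of a single vector $g\in\Pi_j$. So $S_{j,r}$ is a function of the uniformly distributed variable $\theta=\chi(g)$. For an integer $k\ne0$, as $\theta\to0^+$,
$$P(k\theta)\to0,\qquad\sigma_J(k\theta)\to0,\qquad\sigma_{J'}(k\theta)\to0,\qquad B(k\theta)\to-\tfrac12\operatorname{sgn}k.$$

Now take this limit in each translate of (6). The two spine terms cancel, because $\lambda>0$. The terms $-4B_xB_u$ and $-4B_yB_v$ tend to $\operatorname{sgn}a$ and $\operatorname{sgn}b$, which cancel because $ab<0$. Thus $S_{j,r}\to0$ as $\theta\to0^+$. By (11), $r|\overline F_j|\le2C$ for all $r$. This proves the claim.

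We next compute $\overline F_j$ directly. We have $\int_0^1P=\frac13$. For coprime nonzero integers $k,k'$, Parseval's identity gives
$$\int_0^1B(k\theta)B(k'\theta)\,d\theta=\frac1{12kk'}.$$
Write $v=(k/k')u$ and $T^{-1}v=(l/l')u$ with the fractions in lowest terms. Integrating (6), and using $u=-ax$ and $v=-by$, gives
$$0=3\overline F_j=a+b+\frac1a+\frac1b+3\rho_0(J)+3\rho_0(J')-\frac1{kk'}+\frac1{ll'}.$$
Since $\lambda>0$, the nonzero integers $kk'$ and $ll'$ have the same sign. Hence $\big|\frac1{kk'}-\frac1{ll'}\big|<1$, which gives (2). ∎

*Example.* For the slice knot $K(1,-2)$ with $\lambda=2$ and $\theta=\chi(x)$, formula (6) simplifies almost everywhere to $P(2\theta)-P(\theta)$. Its Birkhoff sums telescope, in agreement with Proposition 4.3.

### Proof of Theorem 1

Suppose that a linear combination of the listed knots is rationally slice.

The only listed knot with $|ab|=1$ is the trefoil $K(1,1)$. Its signature function jumps at $e^{2\pi i/6}$, which is not a root of the Alexander polynomial of any other listed knot. The signature jumps of a rationally slice knot vanish [CO93, CK02]. So the coefficient of the trefoil is zero.

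Write the remaining combination as a connected sum, using copies of $K(a,b)$ for positive coefficients and copies of $K(-a,-b)$ for negative ones. Condition (1) holds, because no listed knot occurs with both signs and $a+b\ne0$ for each of them.

By Theorem 2, every summand has $ab\le-2$ and
$$|a+b|\Big(1-\frac1{|ab|}\Big)<1.$$
But the left side is at least $2\cdot\frac12=1$. So there are no summands, and all the coefficients vanish.

By the facts recalled in §1, every double twist knot is rationally slice or is, up to sign, a listed knot. So the listed knots form a basis. Finally, $K_n=K(n,-1)$ is listed for $n\ge3$, and $-K_n=K(-n,1)$ is listed for $n\le-1$. ∎

### Proof of Corollary 3

Write a rationally slice combination as a connected sum of knots with $(a,b)=(-1,n)$ or $(1,-n)$, according to the sign of the coefficient. In the second case the companion is mirrored. The product $ab=-n$ determines $n$, and $\{-1,n\}\neq\{1,-n\}$ for $|n|\ge2$. So (1) holds.

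By Theorem 2, $4n+1$ is a perfect square for every $n$ with nonzero coefficient. This proves (a).

In (b), such an $n$ has the form $k(k+1)$ with $k\ge1$, and (2) reads
$$\Big|n-2+\frac1n+3\rho_0(J)\Big|<1.$$
The values of $n+1/n$ for $n=2,6,12,\dots$ differ pairwise by more than 2. So for a given $J$, at most one such $n$ satisfies this inequality. Omit that value. ∎

### Proof of Corollary 4

In either category the stated knots generate the subgroup, and $K(a,-a)=-K(a,-a)$ has order at most 2.

Map a relation to $\mathcal C_{\mathbb Q}$. By Theorem 1, it involves only the knots $K(a,-a)$. Their Alexander polynomials $a^2t^2-(2a^2+1)t+a^2$ are distinct and symmetric. They are irreducible, since $4a^2+1$ is not a square for $a\ge1$. The Fox–Milnor condition then forces every coefficient to be even. ∎
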